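# Eigenvector entropy, level compressibility, and multifractality of typical critical eigenvectors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For any unitary matrix multiplied by independent uniform phases, we prove that the mean eigenvector entropy equals the mean logarithm of the discriminant, per eigenvalue. This gives the Bogomolny–Giraud relation $\chi+D_1=1$ for all such ensembles, with the compressibility $\chi$ averaged over scales. For the critical Ruijsenaars–Schneider ensemble with $0<a<1$, we prove the conjectured formula $D_1=1-(1-a)^2$ and show that almost all eigenvectors are multifractal. As a consequence we obtain star graphs on which almost all eigenfunctions are multifractal.

## 1. Introduction

For $0\ne\psi\in\mathbb C^N$ put $\mu_j=|\psi_j|^2/\|\psi\|^2$ and

$$H(\psi)=-\sum_j\mu_j\log\mu_j,\qquad D_1(\psi)=\frac{H(\psi)}{\log N},\qquad D_q(\psi)=\frac{\log\sum_j\mu_j^q}{(1-q)\log N}.$$

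The dimension $D_q$ is nonincreasing in $q>0$. At an Anderson transition, and in systems with intermediate level statistics, typical eigenvectors are expected to be *multifractal*: $D_q$ should depend nontrivially on $q$ as $N\to\infty$ [EM].

**Previous results.** Keating and Ueberschär proved multifractal scaling laws for Šeba billiards [KU1], for quasi-equilateral star graphs [KU2], and for averaged Fourier-side measures of point-like scatterers in dimension at least five [KU3]. Nietschmann [N] showed that every admissible scaling law occurs on star graphs along a suitably selected sequence of eigenvalues. These proofs start from explicit formulas for the eigenfunctions. I know of no earlier proof of multifractality, and no rigorous computation of a nontrivial $D_1$, for typical eigenvectors of a critical random matrix ensemble.

Bogomolny and Giraud [BG1] conjectured that $\chi+D_1=1$. Here the level compressibility $\chi$ is the ratio of the variance to the mean of the number of eigenvalues in a large window. The evidence is numerical and perturbative; see also [JHKAV]. A principal example is the Ruijsenaars–Schneider ensemble, for which $\chi=(1-a)^2$ was derived from classical integrability in [BGS], and $D_1=1-(1-a)^2$ was conjectured in [BG1, BG2].

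**Results.** Let $z_1,\dots,z_N$ be independent and uniform on the unit circle, let $Z=\operatorname{diag}(z_j)$, and let $U=ZS$ with $S$ unitary. This class includes quantum graph ensembles, unitary Anderson models and the Chalker–Coddington network. A *random eigenvector* $\psi$ is obtained by sampling $U$ and choosing one of its $N$ eigenvectors uniformly. Let $\Sigma^2(r)$ be the variance of the number of eigenvalues $\lambda_\alpha$ in an arc of length $2\pi r/N$.

**Theorem 1.** *For every unitary $S$ and $N\ge2$, the spectrum of $U$ is almost surely simple, and*

$$\mathbb E H(\psi)=\frac1N\,\mathbb E\sum_{\alpha\ne\beta}\log|\lambda_\alpha-\lambda_\beta|. \tag{1.1}$$

*Moreover, with an absolute implied constant,*

$$\mathbb E D_1(\psi)+\chi_N=1+O\Big(\frac1{\log N}\Big),\qquad \chi_N:=\frac1{\log N}\int_1^{N/2}\frac{\Sigma^2(r)}r\,\frac{dr}r. \tag{1.2}$$

*In particular, if $\Sigma^2(r)/r\to\chi$ as $r\to\infty$ and $r/N\to0$, then $\mathbb ED_1\to1-\chi$.*

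By conditioning, $S$ may also be random and independent of $Z$. Control over all scales is necessary: for independent Haar blocks of size $N^\beta$, $0<\beta<1$, one has $D_1\to\beta$, although $\Sigma^2(r)/r\to1$ for each fixed $r$.

Up to diagonal phases, the Ruijsenaars–Schneider ensemble is the case

$$S_{jk}=\frac{\sin\pi a}{N\sin\big(\pi(j+a-k)/N\big)},\qquad 1\le j,k\le N. \tag{1.3}$$

This is the intermediate quantum map of [GMO] with random phases and shift $a/N$.

**Theorem 2.** *Fix $0<a<1$ and put $D=1-(1-a)^2$. Let $\psi$ be a random eigenvector of the ensemble (1.3).*

1. *$\mathbb EH(\psi)=D\log N+O(1)$. Hence $\chi_N\to(1-a)^2$.*
2. *For every $\varepsilon>0$ there is $\delta>0$ such that, with probability tending to one, $|D_q(\psi)-D|\le\varepsilon$ for all $|q-1|\le\delta$.*
3. *For every positive $q\neq1$ there is $\varepsilon>0$ such that, with probability tending to one, $D_q(\psi)\le D-\varepsilon$ if $q>1$, and $D_q(\psi)\ge D+\varepsilon$ if $q<1$.*

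Thus the dimensions of a typical eigenvector are asymptotically continuous at $q=1$, and nonconstant on each side of $q=1$.

Now take a star graph with edge lengths $l_j$ and waves $\alpha_j\sin kx$ on the edges. Quantize it with the central scattering matrix (1.3), that is, impose $-(\alpha_je^{-ikl_j})_j=S(\alpha_je^{ikl_j})_j$. As in [N], the mass measure is $\mu_j\propto|\alpha_j|^2$. A sequence of mass measures is called multifractal if $\tau(q)=\limsup_N(1-q)D_q$ is not affine on $[1,\infty)$.

**Corollary 3.** *Suppose the lengths are rationally independent for each $N$, and $\max l_j/\min l_j$ is bounded. There are sets $\mathcal G_N$ of eigenvalues, with lower density tending to one, such that every sequence $k_N\in\mathcal G_N$ is multifractal. More precisely, $\tau'(1+)=-D$ and $\tau(q)>-D(q-1)$ for all $q>1$.*

**Scope.** We do not prove that $D_q$ converges for $q\neq1$, and we obtain $\chi=(1-a)^2$ only in the logarithmic mean (1.2). Hermitian models and parameters $a>1$ are not treated.

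Constants $c,C>0$ may depend on $a$. Products and exponentials of vectors are taken coordinatewise, and $|\cdot|_1$ is the $\ell^1$ norm.

## 2. Proof of Theorem 1

Let $\sigma_m$ be the spectral measure of $U$ at the basis vector $e_m$. For $t\ge1$, the entry $(U^t)_{mm}$ is a polynomial in $z_m$ with no constant term. So the average of $\sigma_m$ over $z_m$ is the uniform measure. This is the classical spectral averaging principle (cf. [SW]).

Let $p$ be the characteristic polynomial of $U$, and $p_m$ that of $U$ with row and column $m$ deleted. Then $p_m$ does not depend on $z_m$, and

$$\frac{p_m(\lambda)}{p(\lambda)}=\int\frac{d\sigma_m(\xi)}{\lambda-\xi}.$$

By spectral averaging, almost surely $\sigma_m$ gives no mass to the zeros of $p_m$. A multiple eigenvalue would be a zero of every $p_m$, so the spectrum is simple.

Taking residues, the normalized eigenvectors satisfy $|\psi_\alpha(m)|^2=|p_m(\lambda_\alpha)/p'(\lambda_\alpha)|$. Hence

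$$\sum_\alpha H(\psi_\alpha)=\sum_\alpha\log|p'(\lambda_\alpha)|-\sum_m\int\log|p_m|\,d\sigma_m .$$

Averaging the $m$-th integral over $z_m$ gives the mean of $\log|p_m|$ over the circle. This mean is zero, since $p_m$ is monic with all zeros in the closed unit disc. This proves (1.1).

Let $\mathcal N$ count the eigenvalues in an arc $A$ of length $2\pi r/N$, so that $\mathbb E\mathcal N=r$. We use the argument of [CGK]. If $\mathcal N^{(m)}$ is the count after resampling $z_m$, then $\mathcal N-1\le\mathcal N^{(m)}$ by interlacing. Therefore

$$\mathbb E\,\mathcal N(\mathcal N-1)\le\sum_m\mathbb E\big[\sigma_m(A)\mathcal N^{(m)}\big]=r^2,\qquad\text{so}\qquad 0\le\Sigma^2(r)\le r. \tag{2.1}$$

For $0<y\le\frac12$, integration by parts gives

$$\log(2\sin\pi y)=\int_0^{1/2}\frac{\pi^2\,\big(x^2-(x-y)_+\big)}{\sin^2\pi x}\,dx .$$

Two points at angular distance $2\pi y$ both lie in a uniformly placed arc of length $2\pi x$ with probability $(x-y)_+$. By rotation invariance, (1.1) becomes

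$$\mathbb EH(\psi)=\int_0^{N/2}\Big(r-\frac{r^2}N-\Sigma^2(r)\Big)\frac{\pi^2\,dr}{N^2\sin^2(\pi r/N)} .$$

By (2.1) the bracket is $O(\min(r,r^2))$. The kernel is $r^{-2}+O(N^{-2})$. This gives (1.2), and the last assertion follows using (2.1). ∎

**Rooted eigenvectors.** Almost surely there is a unique vector $\psi^m=\psi^m(z)$ with

$$\psi^m_m=1,\qquad \psi^m_j=z_j(S\psi^m)_j\quad(j\ne m).$$

Unitarity forces $|(S\psi^m)_m|=1$. If $\psi_\alpha(m)\neq0$, then $\psi_\alpha$ is proportional to $\psi^m(z/\lambda_\alpha)$. So spectral averaging gives, for every $\Phi\ge0$ invariant under scalar multiplication,

$$\mathbb E\sum_\alpha|\psi_\alpha(m)|^2\,\Phi(\psi_\alpha)=\mathbb E\,\Phi(\psi^m). \tag{2.2}$$

Put $X_m=\log\|\psi^m\|^2=-\log\mu_m(\psi^m)$.

The matrix (1.3) commutes with a signed cyclic shift. So in that ensemble a symmetric function of $\mu$ has the same law for $\psi$ as for $\psi^m$. Also, for every $m$,

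$$\mathbb EH(\psi)=\mathbb EX_m,\qquad \mathbb E\sum_j\mu_j(\psi)^{1+s}=\mathbb Ee^{-sX_m}. \tag{2.3}$$

## 3. Stable polynomials

Call a polynomial $P$ *stable* if it has degree at most one in each variable, $P(0)=1$, and $P$ has no zeros in the open unit polydisc. Write $P_A$ for $P$ with the variables outside $A$ set to zero.

For stable $P$ we have $P=P|_{z_j=0}\,(1-z_jb_j)$, where $b_j$ is holomorphic in the other variables and $|b_j|\le1$. Hence $|\operatorname{Im}\log P|$ is at most $\pi/2$ times the number of variables, and $\log P$ lies in the Hardy space $H^2$. Consequently:

- integrating $\log|P(z)|$ over the phases outside $A$ gives $\log|P_A(z)|$;
- for a vector $L\ge0$, the function $\log|P(e^{-L}z)|$ is a Poisson average of $\log|P(z)|$.

**Lemma 4.** *Let $P$ be stable and $L\ge0$.*

(a) *For $|s|\le\frac12$,*
$$\mathbb E\,|P(e^{-L}z)/P(z)|^s\le e^{Cs^2|L|_1}.$$

(b) *If $g$ is a complex vector with $|g_j|\le\kappa L_j$ and $\kappa\le\frac14$, then*
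$$\mathbb E\,|P(e^{-L+g}z)/P(e^{-L}z)|\le e^{C\kappa|g|_1}.$$

(c) *If $h\ge0$ and $|u_j|\le e^{h_j/2}$, then $|P(u)|\le e^{|h|_1/2}|P(e^{-h}u)|$.*

*Proof.* By dilation and Fatou's lemma we may assume that $P$ has no zeros in the closed polydisc. Write $\mathbb E_j$ for integration over $z_j$. For $\beta,\beta'$ in the disc, $\xi$ uniform on the circle and $|s|\le\frac12$,

$$1\le\mathbb E\Big|\frac{1-\xi\beta}{1-\xi\beta'}\Big|^s\le1+Cs^2. \tag{3.1}$$

Indeed, the logarithm of the ratio has mean zero and uniformly bounded exponential moments of order $\pm\frac34$.

(a) Fix $j$ and the other phases. The function $b(t)=e^{-tL_j}b_j(e^{-tL}z)$ maps the right half-plane holomorphically into the disc. Differentiating in $t$ gives

$$Y:=\log\Big|\frac{P(e^{-L}z)}{P(z)}\Big|=\frac12\int_0^1\sum_jL_j(\Pi_{j,t}-1)\,dt,\qquad \Pi_{j,t}=\frac{1-|b(t)|^2}{|1-z_jb(t)|^2}.$$

As a function of $z_j$, $e^Y$ is proportional to $R=|1-z_jb(1)|/|1-z_jb(0)|$.

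Under the probability density $\Pi_{j,t}$ we may write $z_j=(\xi+\overline{b(t)})/(1+\xi b(t))$ with $\xi$ uniform. Then

$$R=\Big|\frac{1+\overline{b(t)}\beta_0}{1+\overline{b(t)}\beta_1}\Big|\,\Big|\frac{1-\xi\beta_1}{1-\xi\beta_0}\Big|,\qquad\beta_i=\frac{b(i)-b(t)}{1-\overline{b(t)}\,b(i)}\quad(i=0,1).$$

Schwarz–Pick gives $|\beta_1|\le1-t$, so the first factor is at most $2/t$. Together with (3.1), this yields

$$\operatorname{sgn}(s)\;\mathbb E_j[(\Pi_{j,t}-1)R^s]\le C|s|\,t^{-3/4}\,\mathbb E_jR^s.$$

Hence $\operatorname{sgn}(s)\frac d{ds}\log\mathbb Ee^{sY}\le C|s|\,|L|_1$. Integrate in $s$.

(b) Now put $b(t)=e^{-L_j+tg_j}b_j(e^{-L+tg}z)$, which maps $\{|t|<1/\kappa\}$ into the disc. Schwarz–Pick gives $|b(t)-b(0)|\le\frac83\kappa(1-|b(0)|)$ for $0\le t\le1$. The logarithm of the ratio in (b) is

$$Y=-\operatorname{Re}\int_0^1\sum_jg_j\,\frac{z_jb(t)}{1-z_jb(t)}\,dt.$$

Each fraction has $\mathbb E_j$-mean zero. With $R$ defined as before and $0\le s\le1$, we have $\mathbb E_jR^s\ge1$ and

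$$\Big|\mathbb E_j\frac{z_jb(t)}{1-z_jb(t)}(R^s-1)\Big|\le C\kappa\,\mathbb E_j\frac{1-|b(0)|}{|1-z_jb(0)|^2}\le C\kappa .$$

So $\frac d{ds}\log\mathbb Ee^{sY}\le C\kappa|g|_1$.

(c) Let $B=\{j:|u_j|>1\}$, and obtain $u^*$ from $u$ by replacing $u_j$ with $1/\bar u_j$ for $j\in B$. Regard $P$ as a polynomial in the variables of $B$. Its reflection divided by $P$ is holomorphic on the closed polydisc and unimodular on the torus. The maximum principle gives $|P(u)|\le|P(u^*)|\prod_B|u_j|$.

Now pass from $u^*$ to $e^{-h}u$ one variable at a time, using $|1-\rho x|^2\ge\rho|1-x|^2$ for $|x|\le1$ and $0\le\rho\le1$. ∎

Call a random variable $V\ge0$ *$\sigma$-subgaussian* if $\mathbb Ee^{V^2/\sigma^2}\le2$. The least such $\sigma$ is a norm. The next lemma uses a Hubbard–Stratonovich representation to remove pair interactions from the coefficients of a stable polynomial.

**Lemma 5.** *Let $g$ be a centered complex Gaussian vector with $\mathbb Eg_j^2=0$. Assume*
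$$|g_j|\le\sum_{k=1}^KV_k\ell^k_j,$$
*where the $V_k$ are independent and $\sigma$-subgaussian, and the deterministic vectors $\ell^k\ge0$ satisfy $|\ell^k|_1\le1$. Let $P,\tilde P$ be stable, and suppose that the coefficient of $z^I$ in $\tilde P$ equals that in $P$ times $\exp\sum_{j<l\in I}\mathbb Eg_jg_l$. Then, with $L=M\sum_k\ell^k$,*

$$\mathbb E\,\big|\tilde P(e^{-L}z)/P(e^{-L}z)\big|^{\pm1/4}\le\eta(M,\sigma)^K .$$

*Here $1\le\eta<\infty$. Moreover $\eta\to1$ if $M\to\infty$ with $\sigma$ fixed, or if $\sigma\to0$ with $M$ fixed.*

*Proof.* We have $\tilde P(z)=\mathbb E_gP(e^gz)$ and $P(z)=\mathbb E_g\tilde P(e^{ig}z)$. So it suffices to treat the plus sign.

Put $\kappa=\frac14\min(1,M^{-1/4})$, $i_k=\lfloor V_k/(\kappa M)\rfloor$ and $h=M\sum_ki_k\ell^k$. Then $|g_j|\le\kappa(L_j+h_j)$. Split the expectation according to the value of $\mathbf i=(i_k)$ and apply Lemma 4(c):

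$$\Big|\frac{\tilde P(e^{-L}z)}{P(e^{-L}z)}\Big|\le\sum_{\mathbf i}e^{|h|_1/2}\,\Big|\frac{P(e^{-L-h}z)}{P(e^{-L}z)}\Big|\;\mathbb E_g\Big[\Big|\frac{P(e^{-L-h+g}z)}{P(e^{-L-h}z)}\Big|;\ \mathbf i\Big].$$

Take the power $\frac14$ term by term and integrate in $z$. Hölder's inequality with exponents $\frac43$ and $4$, followed by Lemma 4(a) and (b), bounds the result by

$$\prod_k\ \sum_{i\ge0}e^{CMi}\big(\mathbb E[e^{C\kappa V_k};\,i_k=i]\big)^{1/4}.$$

The term $i=0$ is at most $1+o(1)$ as $\kappa\sigma\to0$. For $i\geq1$ the term is at most $2\exp\big(CMi-(i\kappa M/\sigma)^2/4\big)$. The claims follow. ∎

## 4. An exactly solvable matrix

Let $\Omega=\{1,\dots,N\}$; other integer intervals are handled by translation. Define positive numbers $v_j,w_k$ and a matrix $T$ by

$$v_j^2=a\prod_{k\ne j}\Big(1+\frac a{j-k}\Big),\qquad w_k^2=a\prod_{j\ne k}\Big(1+\frac a{j-k}\Big),\qquad T_{jk}=\frac{v_jw_k}{j+a-k}.$$

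This is the rational Lax matrix of [RS]. Partial fractions give

$$\prod_k\frac{x-k-a}{x-k}=1-\sum_k\frac{w_k^2}{x-k}.$$

At $x=j+a$ this function vanishes and has derivative $v_j^{-2}$. So the rows of $T$ are the normalized eigenvectors of $\operatorname{diag}(k)+ww^{\mathsf T}$, with eigenvalues $j+a$. Thus $T$ is orthogonal and $\|v\|^2=\|w\|^2=aN$. Moreover, for all $u\in\mathbb C^N$ and all $m$,

$$|w\cdot u|^2=a\|u\|^2+\sum_j(j-m)\big(|(Tu)_j|^2-|u_j|^2\big). \tag{4.1}$$

Put $J(d)=-\log(1-a^2/d^2)$, and $J(I)=\sum_{j<l\in I}J(l-j)$ for a set $I$. Cauchy's determinant formula gives

$$\det(1-ZT)=\sum_{I\subset\Omega}e^{J(I)}\prod_{j\in I}(-T_{jj}z_j),\qquad T_{jj}=\exp\Big(-\frac12\sum_{l\in\Omega\setminus\{j\}}J(l-j)\Big). \tag{4.2}$$

Fix $m$ and let $P$ be the stable polynomial (4.2) with $z_m=0$. Put $d_j=|j-m|$. Let $\zeta_j=z_j$ for $j>m$ and $\zeta_j=1/z_j$ for $j<m$. Let $X^T_m$ be the variable $X_m$ for the matrix $T$.

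**Proposition 6.** *There is a stable polynomial $Q$ such that*

$$X_m^T=E_m+2\log|Q(\zeta)|-2\log|P(z)|, \tag{4.3}$$

*where*

$$E_m=\sum_{j\ne m}\log\Big(1+\frac a{d_j}\Big)-\sum_{j<m<l}J(l-j).$$

*The coefficients of $Q$ are obtained from those of $P$ by two changes. The sign of $J(l-j)$ in $J(I)$ is reversed whenever $j<m<l$. Each $T_{jj}$ is multiplied by a number $\rho_j$ with $c/d_j\le-\log\rho_j\le1/d_j$.*

*Proof.* By (4.1), $a\|\psi^m\|^2=|w\cdot\psi^m|^2$. By Cramer's rule, $w\cdot\psi^m=\mathcal D(z)/P(z)$, where $\mathcal D$ is the determinant of $1-ZT$ with row $m$ replaced by $w^{\mathsf T}$.

Letting one node tend to infinity in Cauchy's formula gives, for $m\notin I$,

$$\det\begin{pmatrix}w_m&w_I^{\mathsf T}\\T_{Im}&T_{II}\end{pmatrix}=w_m\det T_{II}\prod_{j\in I}\gamma_j,\qquad\gamma_j=\frac{j-m}{j+a-m}.$$

Hence $\mathcal D(z)=w_mP(\gamma z)$.

Define $Q(\zeta)$ to be $P(\gamma z)$ divided by its monomial with $I=\{j:j<m\}$. Substituting (4.2) and $w_m^2=a\prod_{j\neq m}\gamma_j^{-1}$ gives (4.3) and the stated coefficients, with

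$$\rho_j=\Big(1+\frac a{d_j}\Big)^{-1}\exp\sum_{l:\ (l-m)(j-m)<0}J(l-j).$$

The bounds on $\rho_j$ follow from

$$\sum_{i>d}J(i)\le-a^2\sum_{i>d}\log(1-i^{-2})=a^2\log(1+1/d),\qquad\log(1+a/d)\ge a\log(1+1/d).$$

Finally, $Q(\zeta)$ is a nonzero constant times the determinant of the linear system

$$w\cdot u=0,\qquad u_j=\zeta_j(Tu)_j\ \ (j>m),\qquad(Tu)_j=\zeta_ju_j\ \ (j<m).$$

If all $|\zeta_j|\le1$, then for any solution every term on the right of (4.1) is nonnegative. So $u=0$, and $Q$ is stable. ∎

Stability of $P$ and $Q$ gives the exact formula $\mathbb EX^T_m=E_m$. Summing, we obtain uniformly in $m$

$$\mathbb EX^T_m=(a-a^2)\log\big(m(N+1-m)\big)+a^2\log N+O(1). \tag{4.4}$$

This equals $D\log N+O(1)$ for $m$ in the middle third of $\Omega$, and also on average over all $m$.

## 5. Comparison of models

**Lemma 7.** *Let $\Omega,\Omega'$ be integer intervals of length at most $C_0n$, with $n$ large. Suppose both contain the $n$-neighbourhood of an interval $I$ with $|I|\ge n$. Let $S$ and $S'$ be matrices on $\Omega$ and $\Omega'$, each of the form (1.3) or of the form $T$. Use the same phases for both. Then for some $m\in I$,*

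$$\mathbb E\exp\big(|X_m-X_m'|/16\big)\le C(C_0).$$

*Proof.* Choose a smooth cutoff $0\le\varphi\le1$, equal to $1$ on $I$ and supported within distance $n/4$ of $I$, with $|\varphi^{(i)}|\le C_in^{-i}$. Put $\Delta=S'\varphi-\varphi S$.

*Step 1: $\Delta$ has bounded trace norm.* We use the following criterion. Suppose $y\mapsto f(y)\in\ell^2$ is supported in an interval of length $O(n)$, and $\|f^{(i)}(y)\|\le Cn^{-1/2-i}$ for $i\le2$. Then the matrix with columns $f(k)$ has bounded trace norm, by Fourier expansion in $y$.

With $x=j+a$ and $y=k$, both kinds of matrix have entries $\frac{\sin\pi a}\pi\frac{\Theta(x,y)}{x-y}$, where

$$\Theta=\frac{\pi(x-y)/N}{\sin(\pi(x-y)/N)}\qquad\text{or}\qquad\Theta=\sqrt{\frac{F(x)}{F(y)}},\quad F(x)=\frac{\Gamma(x)\Gamma(N+1-x)}{\Gamma(x-a)\Gamma(N+1+a-x)}.$$

Indeed $v_j^2=\frac{\sin\pi a}\pi F(j+a)$ and $w_k^2=\frac{\sin\pi a}{\pi}F(k)^{-1}$. In both cases $\Theta(x,x)=1$. Within distance $3n/4$ of $I$ we have $F\asymp1$, and derivatives of order $i$ of $F$ and $\Theta$ are $O(n^{-i})$.

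Let $I^+$ be the $n/2$-neighbourhood of $I$. On $I^+\times I^+$,

$$\Delta_{jk}=\frac{\sin\pi a}\pi\,\frac{\Theta'(x,y)\varphi(y)-\varphi(x)\Theta(x,y)}{x-y}+\big(\varphi(j+a)-\varphi(j)\big)S_{jk},$$

where $\Theta'$ belongs to $S'$. The numerator vanishes on the diagonal, so the criterion applies to the first term after a smooth cutoff. The second term has trace norm at most $\sum_j|\varphi(j+a)-\varphi(j)|\le C$.

For $j\notin I^+$ we have $\Delta_{jk}=S'_{jk}\varphi(k)$. The denominators have modulus at least $cn$, and $\|v\|^2\le Cn$, so the criterion applies again. The part $k\notin I^+$ is treated in the same way after transposing.

*Step 2.* Put $u=(1-ZS)^{-1}e_m$ and $u'=(1-ZS')^{-1}e_m$. Then $u=u_m\psi^m$, where $u_m=(1-\xi)^{-1}$ with $\xi$ uniform on the circle. The same holds for $u'$. Also

$$u'=\varphi u+(1-ZS')^{-1}Z\Delta u.$$

Take a singular value decomposition $\Delta=\sum_k s_kx_ky_k^*$. Cauchy–Schwarz and $|u_m'|\ge\frac12$ give

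$$e^{X_m'-X_m}\le8(1+A_mB)\,|u_m|^2,$$

where

$$A_m=\sum_ks_k\frac{|\langle y_k,\psi^m\rangle|^2}{\|\psi^m\|^2},\qquad B=\sum_ks_k\|(1-ZS')^{-1}Zx_k\|^2.$$

By (2.2), $\sum_m\mathbb EA_m=\sum_ks_k\le C$. So $\mathbb EA_m\le C/n$ on average over $m\in I$.

Replace $Z$ by $\xi Z$ with $\xi$ an independent uniform phase. Then $B=\sum_\alpha\omega_\alpha|1-\xi\lambda'_\alpha|^{-2}$, where the weights $\omega_\alpha\ge0$ do not depend on $\xi$ and have sum at most $C$. Arcs of length $\epsilon$ around the poles have probability at most $Cn\epsilon$. The integral of $B$ over their complement is at most $C/\epsilon$. Optimizing in $\epsilon$ gives $\mathbb P(B>nt)\le Ct^{-1/2}$.

Thus $nA_m$, $B/n$ and $|u_m|$ have bounded moments of order $\frac14$, on average over $I$. By Hölder's inequality, the average of $\mathbb Ee^{(X_m'-X_m)/16}$ over $I$ is bounded. Exchange the two models and add the two bounds. ∎

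Apply Lemma 7 to (1.3) and $T$ on $\{1,\dots,N\}$, with $I$ the middle third. Fix the resulting $m$, and from now on write $X$ for the variable $X_m$ of (1.3). Then

$$\mathbb E\exp\big(|X-X_m^T|/16\big)\le C. \tag{5.1}$$

Together with (2.3), (4.4) and Theorem 1, this proves **Theorem 2(1)**.

## 6. Concentration

We first construct the Gaussian vectors needed for Lemma 5. Frullani's formula gives

$$J(d)=\int_0^\infty e^{-td}\,\frac{2(\cosh at-1)}t\,dt .$$

Let $\omega$ be circularly symmetric complex white noise with intensity $2(\cosh at-1)\,dt/t$. For real $f$ and $x\ge1$, put $G_f(x)=\int f(t)e^{-tx}\,d\omega(t)$. Products of two such fields without conjugation have mean zero. Also

$$\mathbb E|G_f'(x)|^2\le\int f(t)^2\,t^3e^{-tx}\,dt.$$

For a nondecreasing weight $\phi\geq0$ we have $\sup_{x\ge n}\phi|G_f|\le\int_n^\infty\phi|G_f'|$. The triangle inequality for the subgaussian norm now gives the following bounds, in which $V$ and $V_k$ are $C$-subgaussian.

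**(G1)** Let $N\le2^K<2N$. Let $G_0,\dots,G_K$ correspond to the indicators of $[1,\infty)$, of $[2^{-k},2^{1-k})$ for $0<k<K$, and of $(0,2^{1-K})$. These fields are independent, and for $1\le x,y\le N$,

$$\sum_k\mathbb E\,G_k(x)\overline{G_k(y)}=J(x+y),\qquad|G_k(x)|\le V_k\,\frac{2^{k-1}}{(2^k+x)^2}.$$

For $k=K$ one uses $|G_K(x)|\le|G_K(1)|+\int_1^N|G_K'|$ instead.

**(G2)** For $n\ge1$, let $G_\pm$ correspond to $f(t)=(nt)^{\pm1/2}$. For $x,y\ge n$,

$$\mathbb E\,G_+(x)\overline{G_-(y)}=J(x+y),\qquad|G_+(x)|\le Vn^{1/4}x^{-5/4},\qquad|G_-(y)|\le V/n.$$

**Proposition 8.** *For every $\varepsilon>0$ there is $\delta>0$ such that, for $|s|\le\delta$,*
$$\mathbb Ee^{s(X-D\log N)}\le CN^{\varepsilon|s|}.$$
*The same holds for $X^T_m$.*

*Proof.* Let $P^0=P_{\{j<m\}}P_{\{j>m\}}$, and define $Q^0$ similarly. Using (G1), put

$$g_j=\sum_kG_k(d_j)\quad(j>m),\qquad g_j=\pm\sum_k\overline{G_k(d_j)}\quad(j<m),\qquad\ell_j^k=\frac{2^{k-1}}{(2^k+d_j)^2}.$$

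Lemma 5 applies to $(P^0,P)$ with the plus sign, and to $(Q^0,Q)$ with the minus sign. Let $L=M\sum_k\ell^k$ with $M\ge1$.

The coefficients are real, so Proposition 6 gives $|Q^0(e^{-L}\zeta)|=|P^0(\rho e^{-L}z)|$. Hence

$$e^{(X_m^T-E_m)/2}=\Big|\frac{Q(\zeta)}{Q(e^{-L}\zeta)}\Big|\,\Big|\frac{Q(e^{-L}\zeta)}{Q^0(e^{-L}\zeta)}\Big|\,\Big|\frac{P^0(\rho e^{-L}z)}{P^0(e^{-L}z)}\Big|\,\Big|\frac{P^0(e^{-L}z)}{P(e^{-L}z)}\Big|\,\Big|\frac{P(e^{-L}z)}{P(z)}\Big|.$$

Lemma 4(a) controls the first, third and fifth factors. Lemma 5 and Jensen's inequality control the other two. By Hölder's inequality, for $|s|\le1/40$,

$$\log\mathbb Ee^{s(X_m^T-E_m)}\le C\big(Ms^2+|s|\log\eta(M,C)\big)\log N.$$

Choose $M$ large and then $\delta$ small. Conclude with (4.4), (5.1) and Cauchy–Schwarz. ∎

By (2.3) and Markov's inequality, $D_{1+\delta}(\psi)\ge D-2\varepsilon$ and $D_{1-\delta}(\psi)\le D+2\varepsilon$ with probability tending to one. Monotonicity in $q$ proves **Theorem 2(2)**.

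## 7. Fluctuations on many scales

Put $c_*=\exp(-\sum_{d\ge1}J(d))$. For an interval $\Omega$, (4.2) gives

$$P_*(z):=\sum_{I\subset\Omega}(-c_*)^{|I|}e^{J(I)}z^I=\det(1-e^{-L^*}ZT),\qquad L^*_j=\frac12\sum_{l\in\mathbb Z\setminus\Omega}J(l-j).$$

So $P_*$ is stable. Let $\mathbf n\neq0$ be a multi-index with finite support in $\mathbb Z$. The coefficient of $z^{\mathbf n}$ in $\log P_*$ is the same for every $\Omega\supset\operatorname{supp}\mathbf n$, and it is translation invariant. Call its square $\nu(\mathbf n)$. The corresponding squared coefficient of $\log\det(1-ZT)$ is

$$e^{2\mathbf n\cdot L^*}\nu(\mathbf n)\ge\nu(\mathbf n). \tag{7.1}$$

Write $|\mathbf n|=\sum_jn_j$, and $\operatorname{diam}\mathbf n$ for the diameter of the support.

**Lemma 9.** *There is $c>0$ such that, for all large $n$, at least $c\log n$ powers of two $t\in[4,n/2]$ satisfy*

$$\nu\{\mathbf n:\ \operatorname{supp}\mathbf n\subset[0,t),\ ct\le|\mathbf n|\le t\}\ge c. \tag{7.2}$$

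*Proof.* In this proof $N$ and $m$ are free variables. Let $\bar\nu$ be $\nu$ restricted to one representative of each translation class. Writing $P_*=P_*|_{z_m=0}(1-z_mb_m)$ and expanding the logarithm gives

$$\sum_{\operatorname{supp}\mathbf n\subset\Omega,\ n_m=k}\nu(\mathbf n)=k^{-2}\,\mathbb E|b_m|^{2k}\qquad(k\ge1). \tag{7.3}$$

*Step 1: $\bar\nu\{|\mathbf n|\ge t\}\le C/t$.* Apply Lemma 4(a) to $P_*$ with $L_j=1/t$, and let $s\to0$. This gives

$$\sum_{\operatorname{supp}\mathbf n\subset\Omega}\nu(\mathbf n)\big(1-e^{-|\mathbf n|/t}\big)^2\le C|\Omega|/t.$$

Divide by $|\Omega|$ and let $|\Omega|\to\infty$.

*Step 2: $\bar\nu\{d\le\operatorname{diam}\mathbf n<2d\}\le C/d$.* By Step 1 we may assume $d$ is large. Apply Lemma 7 to the matrices $T$ on $\Omega=[-3d,3d]$ and $\Omega'=[-d/4,d/4]$. It gives $m\in\Omega'$ with $\|X_m-X_m'\|_2\le C$.

Consider those $\mathbf n$ supported in $\Omega$ that meet both components of $\Omega\setminus\Omega'$. The frequency $\mathbf n$ does not occur in $X_m'$. It does not occur in $\log|Q(\zeta)|$ either, because the frequencies of that function have opposite signs on the two sides of $m$.

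By (4.3), (7.1) and Parseval's identity, those $\mathbf n$ with $n_m=0$ have total $\nu$-mass at most $C$. By (7.3), those with $n_m\ge1$ have mass at most $\pi^2/6$. Each class with diameter in $[d,2d)$ has at least $d/2-2$ translates of the kind considered. This proves Step 2.

*Step 3: for large $N$,*

$$\sum_{\operatorname{diam}\mathbf n<N,\ |\mathbf n|\le N^2}|\mathbf n|\,\bar\nu(\mathbf n)\ge\tfrac12(1-D)\log N. \tag{7.4}$$

Take $\Omega=\{1,\dots,N\}$. Then $L^*_j\ge c/N$ and $|L^*|_1\le C\log N$. For $\operatorname{Re}t>0$, let $u^t$ solve

$$u_m^t=1,\qquad u^t_j=e^{-tL_j^*}z_j(Tu^t)_j\quad(j\ne m).$$

Put $b(t)=e^{-tL^*_m}(Tu^t)_m$, so that $b(1)=b_m$. Orthogonality of $T$ gives

$$1-|b(t)|^2=\sum_j\big(1-e^{-2L_j^*\operatorname{Re}t}\big)|(Tu^t)_j|^2.$$

By Schwarz–Pick, $\frac{1-|b(1)|}{1+|b(1)|}\le\frac1t\,\frac{1-|b(t)|}{1+|b(t)|}$ for $0<t<1$. Letting $t\to0$ gives

$$1-|b_m|^2\le2e^{X_m^T}\sum_jL_j^*\,\mu_j(\psi^m).$$

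By (2.2), the last sum has mean $|L^*|_1/N$ on average over $m$. Now (7.3), (4.4) and Jensen's inequality yield

$$\frac1N\sum_{\operatorname{supp}\mathbf n\subset\Omega}|\mathbf n|\,\nu(\mathbf n)=-\frac1N\sum_m\mathbb E\log(1-|b_m|^2)\ge(1-D)\log N-\log\log N-C.$$

The squared coefficients of $\log\det(1-ZT)$ have sum $O(N^2)$, because its imaginary part is $O(N)$. So by (7.1) the terms with $|\mathbf n|>N^2$ contribute $o(1)$. Each class has at most $N$ translates in $\Omega$, and (7.4) follows.

*Step 4.* By Step 2, classes with $\operatorname{diam}\mathbf n\ge M|\mathbf n|$ contribute at most $CM^{-1}\log N$ to (7.4). Since $D<1$, we can discard them by fixing a large power of two $M$.

By Step 1, each dyadic range of $|\mathbf n|$ contributes at most $C$. So at least $c\log N$ powers of two $r\le N^2$ satisfy

$$\bar\nu\{r\le|\mathbf n|<2r,\ \operatorname{diam}\mathbf n<2Mr\}\ge c/r.$$

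Counting translates shows that $t=4Mr$ satisfies (7.2). Take $N=\lfloor\sqrt{n/(8M)}\rfloor$. ∎

Return to the root $m$ of (5.1). For $n\le N/20$ put

$$\mathcal I=(m,m+n],\qquad Y_{\mathcal I}=\log|P_{\mathcal I}(\rho z)/P_{\mathcal I}(z)|.$$

**Proposition 10.** *For $0<|s|\le\frac18$ there is $c_s>0$ such that $\mathbb Ee^{-sY_{\mathcal I}}\ge n^{c_s}$ for all large $n$.*

*Proof.* Let $\Lambda\ge8$. Choose scales $t_1<\dots<t_K$ from Lemma 9 with $t_{k+1}\ge\Lambda t_k$ and $K\ge c\log n/\log\Lambda$. Put $R_k=m+[t_k,2t_k)$ and $R=\bigcup_kR_k$. Set

$$\ell^k=\frac1{3t_k}\big(1_{R_k}+\Lambda\,1_{R_1\cup\dots\cup R_{k-1}}\big),\qquad L=\sum_k\ell^k.$$

Then $|\ell^k|_1\le1$, and $L_j\le1/t_k$ on $R_k$. Define

$$Y=\log\Big|\frac{P_R(\rho e^{-L}z)}{P_R(e^{-L}z)}\Big|,\qquad Y_k=\log\Big|\frac{P_{R_k}(\rho e^{-L}z)}{P_{R_k}(e^{-L}z)}\Big|.$$

Since $Y$ is a Poisson average of $Y_{\mathcal I}$, Jensen's inequality gives $\mathbb Ee^{-sY_{\mathcal I}}\ge\mathbb Ee^{-sY}$.

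The $Y_k$ are independent and centered. Lemma 4(a) gives $\mathbb Ee^{|Y_k|/2}\le C$. By (7.1), (7.2) and the bounds on $\rho$,

$$\mathbb EY_k^2\ge\frac12\sum_{\operatorname{supp}\mathbf n\subset R_k}\nu(\mathbf n)\,e^{-2\mathbf n\cdot L}(1-\rho^{\mathbf n})^2\ge c.$$

Hence $\mathbb Ee^{-sY_k/2}\ge1+cs^2$, with $c$ independent of $\Lambda$.

For each $k$ take an independent copy of (G2) at scale $t_k/4$. Define a vector $g^k$, zero on later blocks, by

$$g^k_j=\Lambda^{-1/2}G_+(d_j-t_k/2)\ \text{ on }R_k,\qquad g_j^k=\Lambda^{1/2}\,\overline{G_-(t_k/2-d_j)}\ \text{ on earlier blocks}.$$

The vector $g=\sum_kg^k$ produces exactly the interactions $J$ between different blocks. So Lemma 5 applies to $\prod_kP_{R_k}$ and $P_R$, with $M=1$ and $\sigma=C\Lambda^{-1/2}$. It also applies after the substitution $z\mapsto\rho z$. By Cauchy–Schwarz,

$$\mathbb Ee^{s(Y-\sum_kY_k)}\le\eta^K,\qquad\text{where }\eta\to1\text{ as }\Lambda\to\infty.$$

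A second application of Cauchy–Schwarz gives $\mathbb Ee^{-sY}\ge(1+cs^2)^{2K}\eta^{-K}$. Choose $\Lambda$ so that $\eta\le1+cs^2$. ∎

## 8. From averages to typical eigenvectors

Large averaged moments could be caused by rare eigenvectors. The following deterministic estimate for (1.3) lets us exclude this. Put $B=\{j:d_j\le4n\}$.

**Lemma 11.** *Let $n\le N/40$. Let $\mu,\mu'$ be the mass measures of $\psi^m$ for two phase configurations that agree outside $B$. If $n\sqrt{\mu(B)}\le c$, then*

$$|\mu-\mu'|_1\le Cn\sqrt{\mu(B)},\qquad\mu'(B)\le Cn^2\mu(B).$$

*Moreover, $ZS$ has simple spectrum for every choice of phases.*

*Proof.* Choose $x_0\in\mathbb Z+\frac{1+a}2$ within distance $1$ of $m+N/2$. Put $f(x)=\cot(\pi(x_0-x)/N)$. No interval $[j,j+a]$ contains a pole, so $f(j+a)-f(j)\ge\pi a/N$.

By the subtraction formula for the cotangent, the matrix $(f(j+a)-f(k))S_{jk}$ has rank one. If $u$ is in its kernel, then $\sum_jf(j+a)|(Su)_j|^2=\sum_jf(j)|u_j|^2$. Since $\|Su\|=\|u\|$, it follows that

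$$\frac{\pi a}N\|u\|^2\le\sum_j\big(f(j+a)-f(m)\big)\big(|u_j|^2-|(Su)_j|^2\big). \tag{8.1}$$

So the kernel, a hyperplane, contains no nonzero $u$ with $|u_j|=|(Su)_j|$ for all $j$. This proves simplicity.

It also lets us scale the two rooted vectors $\psi,\psi'$ so that $\|\psi\|=1$ and $u=\psi-\psi'$ lies in the kernel. The terms of (8.1) with $j\notin B$ vanish. For $j\in B$ the first factor is $O(n/N)$. The second factor has modulus at most $4|\psi_j||\psi_j'|$, because only the cross terms survive. Thus

$$\|u\|^2\le Cn\|\psi_B\|\big(\|\psi_B\|+\|u\|\big).$$

Hence $\|u\|\le Cn\|\psi_B\|$, and both estimates follow. ∎

**Proof of Theorem 2(3).** By monotonicity it suffices to treat $q=1+s$ with $|s|>0$ small. Take $n=\lfloor N^{D/12}\rfloor$. Let $\mathcal F$ be the complement of $B$, and write $\mathbb E_B$ for integration over the phases in $B$. Below, $\mu$ is the mass measure of $\psi^m$.

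*Step 1: a conditional lower bound.* Take two independent copies $G_\pm,\tilde G_\pm$ of (G2) at scale $n$. On the right part of $\mathcal F$ put $g_j=G_+(d_j-2n)$, and on the left part put $g_j=\tilde G_+(d_j-2n)$. On $\mathcal I$ put

$$g_j=\overline{G_-(2n-d_j)}\pm\overline{\tilde G_-(2n+d_j)}.$$

Apply Lemma 5 with $K=M=1$ and $\ell_j=cn^{1/4}\max(n,d_j)^{-5/4}$. The plus sign compares $P_{\mathcal I\cup\mathcal F}$ with $P_{\mathcal I}P_{\mathcal F}$, and the minus sign does the same for $Q$. Lemma 4(a) removes the factors $e^{-\ell}$ at bounded cost.

Combining this with (4.3) and (5.1), we obtain

$$\mathbb E[X\mid z_{\mathcal I\cup\mathcal F}]=X_{\mathcal F}+2Y_{\mathcal I}+\mathcal E,\qquad X_{\mathcal F}:=\mathbb E[X^T_m\mid z_{\mathcal F}],\qquad\mathbb Ee^{c|\mathcal E|}\le C.$$

By Jensen's inequality and Cauchy–Schwarz,

$$\mathbb E_B\,\mu_m^s\ge e^{-sX_{\mathcal F}}\,\frac{(\mathbb Ee^{-sY_{\mathcal I}})^2}{\mathbb E_Be^{s\mathcal E}}.$$

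By Proposition 8, both $X$ and $X_{\mathcal F}$ equal $(D+o(1))\log N$ in probability. By (2.2), $\mathbb E[\mu(B)/\mu_m]\le|B|$. So Proposition 10 and Markov's inequality show that, with probability $1-o(1)$,

$$\mathbb E_B\,\mu_m^s\ge N^{-sD}n^{c_s},\qquad n^{-1}\le N^D\mu(B)\le n^2,\qquad\mathbb E_B[\mu(B)/\mu_m]\le n^2. \tag{8.2}$$

*Step 2: truncation.* Suppose (8.2) holds, and recall that $N^{-D/2}\le n^{-6}$. Apply Lemma 11 in both directions. Any change of the phases in $B$ then gives a measure $\mu'$ with

$$|\mu-\mu'|_1\le Cn^{-4},\qquad cn^{-3}\le N^D\mu'(B)\le Cn^4. \tag{8.3}$$

Hence $\mathbb E_B\mu_m\le CN^{-D}n^4$ and $\mathbb E_B\mu_m^{-1}\le CN^Dn^5$. Since $|s|\le\frac14$, Jensen's inequality gives $\mathbb E_B\mu_m^{2s}\le N^{-2sD}n^3$.

Put $\theta=N^{-sD}n^3$. From $\min(1,y)\ge y-y^2$ we get

$$\mathbb E_B\min(1,\mu_m^s/\theta)\ge\tfrac12n^{c_s-3}. \tag{8.4}$$

*Step 3: self-averaging.* Define

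$$W=\sum_j\mu_j\min(1,\mu_j^s/\theta),\qquad w_0=n^{c_s/2-3}.$$

The function $W$ is symmetric and $2$-Lipschitz in $\ell^1$.

Let $\mathcal A$ be the set of configurations $z_{\mathcal F}$ for which (8.2) and $W\le w_0$ hold together with positive conditional probability. Then $\mathbb P(\mathcal A)\ge\mathbb P(W\le w_0)-o(1)$. On $\mathcal A$, (8.4) holds, and (8.3) gives $W\le2w_0$ for almost every $z_B$.

By (2.2) and cyclic symmetry,

$$2w_0\ge\mathbb E[W;\ W\le2w_0]=\mathbb E\big[\min(1,\mu_m^s/\theta);\ W\le2w_0\big]\ge\tfrac12n^{c_s-3}\,\mathbb P(\mathcal A).$$

So $\mathbb P(W\le w_0)\to0$. With probability tending to one,

$$\sum_j\mu_j^{1+s}\ge\theta W\ge N^{-sD}n^{c_s/2}.$$

The left side has the same law for a random eigenvector. Taking logarithms and dividing by $-s\log N$ proves both cases of the assertion. ∎

## 9. Proof of Corollary 3

We use the torus flow of Barra and Gaspard [BaG]; see also [BW]. Put $\psi_j=\alpha_je^{ikl_j}$ and $z_j=-e^{2ikl_j}$. The vertex condition becomes $ZS\psi=\psi$.

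By Lemma 11 the eigenvalue $1$ is always simple. The derivative of its eigenphase with respect to $\arg z_j$ is $\mu_j$. So $\{\det(1-ZS)=0\}$ is a smooth compact hypersurface in the torus, with normal proportional to $\mu$, and the flow is transverse to it.

By unique ergodicity, the crossings equidistribute according to the flux measure. The flux measure of the $m$-th coordinate field is the pullback of Haar measure under the projection that forgets $z_m$, and this projection is almost everywhere one-to-one. So the limiting law of the mass measures is

$$\frac{\sum_ml_m\operatorname{Law}\big(\mu(\psi^m)\big)}{\sum_ml_m}.$$

By (2.2), this is at most $\max l_j/\min l_j$ times the law for a random eigenvector. Each conclusion of Theorem 2(2) and 2(3), slightly relaxed to an open condition, therefore holds on a set of eigenvalues whose lower density tends to one.

A diagonal argument over rational $q$ and $\varepsilon$ gives the sets $\mathcal G_N$. Part (2) gives $\tau'(1+)=-D$, and part (3) gives $\tau(q)>-D(q-1)$ for $q>1$. ∎
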